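\documentclass[]{article}
\usepackage[english]{babel}
\usepackage{amssymb,amsmath}
\newcommand{\qed}{\hfill$\diamond$}
\newcommand{\pf}{\noindent{\bf Proof: }}
\newcommand{\cW}{{\cal W}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cM}{{\cal M}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{problem}[theorem]{Problem}
\newtheorem{lemma}[theorem]{Lemma}
\begin{document}

\title{Arc-strong orientations and completions\\ with prescribed degree parities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a deterministic polynomial time algorithm which, for a graph $G$ and an
integer $k$, finds a $k$-arc-strong orientation of $G$ with in-degrees of
prescribed parities, or certifies that none exists. This answers a question of
Frank and Kir\'aly, which to our knowledge was open already for strong
orientations. More generally, each vertex may have a list of allowed in-degrees,
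provided that no list skips two consecutive values. In contrast, for every fixed
$k\geq 1$ it is NP-complete to decide whether a partially oriented graph can be
completed to a $k$-arc-strong oriented graph with all in-degrees even.

The algorithm rests on a description of the in-degree vectors of $k$-arc-strong
orientations as the bases of a matroid defined by counting subspaces of a binary
vector space. We prove that the matroid parity problem is polynomial time solvable
for all matroids of this kind.

\noindent{\bf Keywords:} orientation completion problem, $k$-arc-strong orientation,
parity constraint, matroid parity, double circuit, NP-complete,
polynomial time algorithm.
\end{abstract}

\section{Introduction}

Bang-Jensen, Huang and Zhu \cite{BHZ} began the systematic study of
{\bf orientation completion problems}, in which the undirected edges of a partially
oriented graph have to be oriented so that the result belongs to a given class.
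When the input has no arcs we speak of the {\bf orientation problem} for the class.
Among the classes they considered are those defined by connectivity. Completion to
a $k$-arc-strong oriented graph is polynomial, by submodular flows. Completion to
a $k$-strong oriented graph is NP-complete for $k\geq 3$, and H\"orsch and Szigeti
\cite{HS} later proved this for $k=2$.

Submodular flows also handle upper and lower bounds on the in-degrees. The simplest
degree condition that they do not handle is parity. By itself, parity is easy: a
connected graph with edge set $E$ has an orientation whose vertices of odd in-degree
form a given set $T$ if and only if $|T|+|E|$ is even. The combination of parity and
connectivity has been much more resistant.

Nebesk\'y's theorem on maximum genus \cite{Neb} settles the case where every vertex
must be reachable from a root. Frank, Jord\'an and Szigeti \cite{FJS} extended this
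to rooted $k$-arc-connectivity. Further rooted results are due to Kir\'aly and
Szab\'o \cite{KS} and to Makai, Pap and Szab\'o \cite{MPS}. Frank and Kir\'aly
\cite{FK} characterized the graphs which have a $k$-arc-strong orientation for
{\em every} set $T$ with $|T|+|E|$ even. They left open the problem for a
{\em given} set $T$, which is also on the list of open problems of the Egerv\'ary
Research Group \cite{Egres}. As far as we know, it was not known to be in coNP even
for $k=1$.

We solve this problem for all $k$. Call a non-empty set $B$ of integers a
{\bf tame list} if, of any two consecutive integers between $\min B$ and $\max B$,
at least one belongs to $B$. Intervals are tame lists, and so are arithmetic
progressions with difference two.

\begin{theorem}\label{main}
There is a deterministic polynomial time algorithm which, given a graph $G=(V,E)$,
an integer $k\geq 1$ and a tame list $B_v\subseteq\{0,\ldots,d(v)\}$ for each
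$v\in V$, finds a $k$-arc-strong orientation of $G$ with $d^-(v)\in B_v$ for all
$v$, or decides that there is none.
\end{theorem}

For parity constraints we also obtain a good characterization
(Theorem~\ref{parity}). Tameness is the same condition as in the general factor
problem, which is polynomial for tame lists \cite{Cor} and NP-complete in general.
Theorem~\ref{main} does not extend to partially oriented graphs unless P${}={}$NP
(Theorem~\ref{hard}). Thus parity separates the orientation problem for
$k$-arc-strong oriented graphs from the completion problem.

Our problem is an instance of matroid parity, which is intractable for general
matroids \cite{JK,Lov81}. Lov\'asz \cite{Lov80,Lov81} solved it for matroids given by
a matrix, but we have no such matrix. Instead we embed our matroid in a larger one,
whose elements are the subspaces of a vector space built from the cographic matroid
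of $G$. We show that this larger matroid has a constructive form of the double
circuit property of Dress and Lov\'asz \cite{DL}. The idea of passing to a full
Dilworth truncation has precedents in the work of Bj\"orner and Lov\'asz \cite{BL}
and of Hochst\"attler and Kern \cite{HK} on pseudomodular lattices, and in Makai's
min-max theorem for count matroids \cite{Mak}. Our matching algorithm adapts that of
Lov\'asz, and borrows from \cite[Chapter 43]{Sch} the device of storing a collection
of matchings. As those sources assume a linear representation, we give a full proof.

Section~\ref{terms} fixes notation and states the results we use. The hardness
result is in Section~\ref{npc}. Sections~\ref{count} and~\ref{match} treat the
subspace matroids and their parity problem, and Section~\ref{polys} applies this to
orientations. We end with remarks and open problems in Section~\ref{remarks}.

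\section{Terminology and preliminary results}\label{terms}

Graphs have at least two vertices and no loops. Except in Section~\ref{npc} they may
have parallel edges. A digraph is {\bf $k$-arc-strong} if at least $k$ arcs enter
every non-empty proper subset of its vertices. For a graph $G=(V,E)$ we write
$i(Y)$ for the number of edges with both ends in $Y\subseteq V$, and $c(F)$ for the
number of components of $G-F$, where $F\subseteq E$. For a vector $x$ indexed by $V$
we put $x(Y)=\sum_{v\in Y}x(v)$.

\begin{theorem}\cite{NW}\label{nw}
A graph has a $k$-arc-strong orientation if and only if it is
$2k$-edge-connected.\qed
\end{theorem}

\begin{theorem}\cite{Hak}\label{hakimi}
An integer vector $m$ is the in-degree vector of an orientation of $G=(V,E)$ if and
only if $m(V)=|E|$ and $m(Y)\geq i(Y)$ for all $Y\subseteq V$. Such an orientation
can be found in polynomial time.\qed
\end{theorem}

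In an orientation with in-degree vector $m$, exactly $m(Y)-i(Y)$ arcs enter $Y$.
Hence being $k$-arc-strong depends only on $m$.

For matroids we follow \cite{Ox}. The rank function is denoted by $r$.

\begin{theorem}[Edmonds, see {\cite[Section 11.1]{Ox}}]\label{edmonds}
Let $f$ be an increasing submodular integer-valued function on the subsets of a
finite set. The sets $I$ such that $|J|\leq f(J)$ for every non-empty $J\subseteq I$
are the independent sets of a matroid.\qed
\end{theorem}

A submodular set function given by a polynomial time oracle can be minimized in
polynomial time, and its unique smallest minimizer can be found
\cite[Chapter 45]{Sch}.

Suppose that $r(D)=|D|-2$ in some matroid, and let $D'$ be the union of the circuits
contained in $D$. The dual of the restriction to $D'$ is loopless of rank two. Let
$D_1,\ldots,D_d$ be its parallel classes. Then the circuits in $D$ are exactly the
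sets $D'\setminus D_i$. So either $d=2$ and there are just two circuits, which are
disjoint, or $d\geq3$ and any two circuits meet.

\section{Hardness of completions with even in-degrees}\label{npc}

\begin{theorem}\label{hard}
For every fixed $k\geq 1$, the orientation completion problem is NP-complete for the
class of $k$-arc-strong oriented graphs in which every in-degree is even.
\end{theorem}

\pf The problem is clearly in NP, and we reduce 3-SAT to it. A regular tournament on
$4k+1$ vertices is $2k$-arc-strong and has all in-degrees equal to $2k$. Take one
such tournament $R$, with vertices $r_1,\ldots,r_{4k+1}$, and one such tournament
$Q_j$ for each clause. In $Q_j$ choose a vertex $q_j$ and three further vertices to
represent the literals of the clause. Add arcs from $q_j$ to $r_1,\ldots,r_k$ and
from $r_{k+1},\ldots,r_{2k-1}$ to $q_j$. If $k$ is even, delete one arc of $Q_j$
entering $q_j$.

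For each variable form an undirected cycle of even length at least four, whose
positions are alternately called positive and negative. Place each vertex
representing an occurrence of the variable at a position of its sign, so that no two
of them are consecutive. Put new vertices, called {\bf fillers}, at the other
positions. If the number of clauses plus the number of fillers is odd, add one more
filler lying on no cycle. Each filler gets arcs to $r_1,\ldots,r_k$ and from
$r_{k+1},\ldots,r_{3k}$.

Now an even number of arcs enter every vertex. So a completion has all in-degrees
even if and only if, on each cycle, either all edges point to positive positions or
all edges point to negative positions. Read these two possibilities as the values
true and false.

If a clause is not satisfied, then only $k-1$ arcs enter $Q_j$. Suppose that all
clauses are satisfied, and delete any $k-1$ arcs. Then $R$ and all $Q_j$ remain
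strong, and every filler keeps an arc to $R$ and an arc from $R$. Each $Q_j$ keeps
an arc to $R$ and an arc from $R$ or from a filler. Hence the completion is
$k$-arc-strong.\qed

\section{Matroids defined by counting subspaces}\label{count}

Let $\Lambda$ be a finite-dimensional vector space over $GF(2)$, let $k$ be an
integer and let $\cW$ be a finite multiset of subspaces of $\Lambda$. Subspaces are
given by bases, and multisets are listed with repetitions. For a multiset $\cal A$
of subspaces and a subspace $S$, let ${\cal A}[S]$ be the number of members of
$\cal A$ contained in $S$. Put
\[ g(S)=\dim S-\cW[S]-k. \]
Since dimension is modular,
\begin{equation}\label{sub}
\begin{split}
g(S)+g(T)&-g(S\cap T)-g(S+T)\\
&=|\{W\in\cW: W\subseteq S+T,\ W\not\subseteq S,\ W\not\subseteq T\}|\ \geq\ 0.
\end{split}
\end{equation}

An {\bf element} is a labelled copy of a subspace of $\Lambda$. Every subspace has an
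unlimited supply of copies. A finite set $I$ of elements is {\bf sparse} if
\[ I[S]\leq g(S)\quad\text{for every subspace $S$ with $I[S]\geq1$.} \]

For a finite set $J$ of elements, let $f(J)$ be the minimum of $g$ over the subspaces
containing all members of $J$. By (\ref{sub}), the subspaces attaining this minimum
are closed under intersection. Denote the smallest one by $S(J)$. Every subspace $T$
has $g(T+S(J))\geq g(S(J))$, so (\ref{sub}) also gives
\begin{equation}\label{meet}
g(T\cap S(J))\leq g(T).
\end{equation}

\begin{lemma}\label{matroid}
The sparse sets are the independent sets of a matroid ${\sf M}(\cW,k)$ of finite
rank. Its contraction by a sparse set $X$ coincides, on the remaining elements, with
${\sf M}(\cW+X,k)$, where $\cW+X$ is the multiset union. The subspace $S(J)$ and the
rank $r(J)$ can be computed in polynomial time.
\end{lemma}

\pf The function $f$ is increasing, and it is submodular by (\ref{sub}). A set $I$ is
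sparse if and only if $|J|\leq f(J)$ for all non-empty $J\subseteq I$. So
Theorem~\ref{edmonds} applies, and a non-empty sparse set has at most $g(\Lambda)$
elements. If $X$ is sparse and disjoint from $I$, then $I\cup X$ is sparse exactly
when $I[S]\leq g(S)-X[S]$ whenever $I[S]\geq 1$. This proves the second claim.

A subspace attaining $f(J)$ is the sum of the members of $J$ and of the members of
$\cW$ inside it, since otherwise that sum would have a smaller value of $g$. Hence
$S(J)=\sum J+\sum\cW'$, where $\cW'$ is the smallest minimizer of the submodular
function $\cW'\mapsto\dim(\sum J+\sum\cW')-|\cW'|$. This gives $S(J)$ and $f(J)$.
To test whether $I$ is sparse, minimize $f(J)-|J|$ subject to $a\in J\subseteq I$,
for each $a\in I$. Ranks are then computed greedily.\qed

\medskip

The next lemma is the reason for allowing all subspaces as elements. By
Lemma~\ref{matroid} it also holds in every contraction by a sparse set.

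\begin{lemma}\label{kernel}
Let $D$ be a set of elements with $r(D)=|D|-2$ which contains two distinct
intersecting circuits. Then we can find in polynomial time a new element $x$ which is
not a loop and is spanned by every circuit in $D$.
\end{lemma}

\pf We may assume that $D$ is the union of its circuits. These are the sets
$C_i=D\setminus D_i$, where $D_1,\ldots,D_d$ is a partition of $D$ and $d\geq3$. Each
$C_i$ has at least two elements, so $f(C_i)=|C_i|-1$. Also $f(D)\geq |D|-2$, because
$D$ contains a non-empty sparse set of this size. Put $S_i=S(C_i)$ and $S=S(D)$.
Applying (\ref{meet}) with $T=S_i$ and $J=D$ shows that $S_i\subseteq S$.

Let $i\neq j$. The set $C_i\cap C_j$ is non-empty and sparse, and $C_i\cup C_j=D$.
Therefore
\[ g(S_i\cap S_j)+g(S_i+S_j)\geq |C_i\cap C_j|+|D|-2=g(S_i)+g(S_j). \]
By (\ref{sub}), equality holds. This has two consequences. First,
$g(S_i+S_j)=|D|-2$, so $S_i+S_j=S$ by the minimality of $S$. Second, every member of
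$\cW$ contained in $S$ is contained in $S_i$ or in $S_j$. As $i$ and $j$ were
arbitrary, such a member lies in all but at most one of $S_1,\ldots,S_d$.

Let $Z=S_1\cap\cdots\cap S_d$. We obtain
\[ \cW[S]-\cW[Z]=\sum_i(\cW[S]-\cW[S_i]),\qquad
\dim S-\dim Z\leq\sum_i(\dim S-\dim S_i). \]
Hence
\[ g(S)-g(Z)\leq\sum_i(g(S)-g(S_i))=\sum_i(|D_i|-1)=|D|-d, \]
which gives $g(Z)\geq d-2\geq1$. For any subspace $T\supseteq Z$, applying
(\ref{meet}) $d$ times gives $g(T)\geq g(Z)\geq1$. Thus a new copy $x$ of $Z$ is not
a loop.

Finally, let $a\in C_i$. The set $C_i-a$ is sparse, while $C_i-a+x$ has
$g(S_i)+1$ members inside $S_i$. So $C_i$ spans $x$. The circuits $C_i$ and the
subspaces $S_i$ can be computed by Lemma~\ref{matroid}.\qed

\section{The parity problem for subspace matroids}\label{match}

Let $\cE$ be a finite set of disjoint {\bf pairs} of elements of ${\sf M}(\cW,k)$.
Rank, span and circuits of a set of pairs refer to the union of these pairs. A set
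$M$ of pairs is a {\bf matching} if $r(M)=2|M|$. For a sparse set $X$ of new
elements, $r_X$ denotes the rank function of the contraction by $X$.

\begin{theorem}\label{matching}
The maximum size of a matching in $\cE$ equals the minimum of
\begin{equation}\label{dual}
|X|+\sum_{i}\left\lfloor r_X(\cE_i)/2\right\rfloor
\end{equation}
over all sparse sets $X$ of new elements and all partitions $\cE_1,\cE_2,\ldots$ of
$\cE$. A maximum matching and a minimizer of (\ref{dual}) can be found in
deterministic polynomial time.
\end{theorem}

The inequality $\max\leq\min$ follows from the next lemma.

\begin{lemma}\label{submatching}
Every matching $M$ has a subset of at least $|M|-|X|$ pairs which is a matching in
the contraction by $X$. It can be found greedily.
\end{lemma}

\pf Let $N\subseteq M$ be maximal with $N\cup X$ independent. Each further pair of
$M$ raises the rank by at most one, so
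$2|M|\leq r(M\cup X)\leq |X|+2|N|+(|M|-|N|)$.\qed

\medskip

A set $\Phi$ of pairs is a {\bf flower} if $r(\Phi)=2|\Phi|-1$. A flower contains a
unique circuit, and the pairs meeting this circuit form its {\bf core}. A subset of
$\Phi$ fails to be a matching exactly when it contains the core. If $h$ is in the
core, then $\Phi-h$ is a matching which does not span $h$. If a matching $M$ does not
span a pair $e$, then $M+e$ is either a matching or a flower with $e$ in its core. In
the second case, passing to the matching $M+e-h$, where $h\neq e$ is in the core, is
called {\bf exchanging} $h$ for $e$.

\begin{lemma}\label{pull}
Let $\Psi$ be a set of pairs, and let $x$ be an element spanned by every subset of
$\Psi$ that is not a matching. Let $N$ be a matching and $Y$ a set of elements with
$x\in Y$ and
\[ r(N\cup Y)=2|N|+|Y|<r(\Psi). \]
Then we can find in polynomial time a matching $N'\subseteq N\cup\Psi$ with
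$|N'|=|N|+1$, $|N'\cap\Psi|>|N\cap\Psi|$ and $r(N'\cup Y)>2|N|+|Y|$. In particular,
if $|Y|=2$, then $N'$ does not span $Y$.
\end{lemma}

\pf Choose $e\in\Psi$ not spanned by $N\cup Y$. If $N+e$ is a matching, it is the
required $N'$. Otherwise it is a flower, and $r((N+e)\cup Y)=r(N+e)+|Y|$. So its core
does not span $x$, and therefore contains a pair $h\notin\Psi$. Exchange $h$ for $e$.
The hypotheses still hold and $|N\cap\Psi|$ has grown, so we can repeat.\qed

\begin{lemma}\label{double}
Let $\Phi$ be a flower with core $C$, let $e$ be a pair not spanned by $\Phi$, and put
$\Psi=\Phi+e$. In polynomial time we can reach one of the following conclusions.
\begin{itemize}
\item[(a)] We have a matching in $\Psi$ of size $|\Phi|$.
\item[(b)] $r(\Psi)=2|\Phi|$, and we have a new non-loop $x$ spanned by every subset of
$\Psi$ that is not a matching.
\item[(c)] $r(\Psi)=2|\Phi|$, and $\Psi$ contains exactly two circuits. The sets of
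pairs meeting them, called the two cores of $\Psi$, are $C$ and a set $C'$ disjoint
from $C$ with $e\in C'$.
\end{itemize}
In case (c), $\Psi-h$ is a flower with core $C$ for every $h\in C'$.
\end{lemma}

\pf If $r(\Psi)=2|\Phi|+1$, then $\Psi$ is a flower and we get (a). Otherwise
$r(\Psi)=2|\Phi|=2|\Psi|-2$. If two circuits in $\Psi$ meet, Lemma~\ref{kernel} gives
(b). If not, there are exactly two circuits. When some pair meets both, deleting it
gives (a). In the remaining case we have (c).\qed

\medskip

We come to the main step of the algorithm.

\begin{lemma}\label{step}
Suppose that every pair has rank two and that $M$ is a matching of size $m$. Let
$\Gamma$ be a set of elements. Assume that, for any element $z$, we can in polynomial
time either confirm that $z\in\Gamma$, or confirm that $z\notin\Gamma$ and produce a
matching $M_z$ of size $m$ that does not span $z$. Then we can find in polynomial
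time one of the following:
\begin{itemize}
\item[(i)] an {\bf improvement}, that is, a matching of size $m+1$, or a matching of
size $m$ and an element of $\Gamma$ which it does not span;
\item[(ii)] a flower with $m+1$ pairs and a new non-loop $x\in\Gamma$ spanned by its core;
\item[(iii)] a partition of $\cE$ with $\sum_i\lfloor r(\cE_i)/2\rfloor\leq m$.
\end{itemize}
\end{lemma}

\pf We stop as soon as we have (i) or (ii). Let $\cE_0$ be the set of pairs with both
elements in $\Gamma$. Whenever a matching $N$ of size $m$ does not span a pair $e$, we
may assume that $N+e$ is a flower whose core avoids $\cE_0$, since otherwise we have
(i). In particular $e\notin\cE_0$. Every pair $e\notin\cE_0$ has an element
$z\notin\Gamma$, and so lies in the core of the flower $\Phi_e=M_z+e$.

\medskip\noindent{\bf Step 1.} {\em If $M\cap\cE_0$ does not span $\cE_0$, we find (i)
or (ii).}

Let $a$ be an element of a pair $e_a\in\cE_0$ that is not spanned by $M\cap\cE_0$.
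Then $e_a\notin M$. If a matching $N$ spans $a$, call the smallest subset of $N$
spanning $a$ the {\bf support} of $a$ in $N$. We may assume that $M$ spans $a$. Then
the support of $a$ in $M$ contains a pair $p\notin\cE_0$.

Start with $M'=M$. Since $r(\Phi_p)=2m+1$, some $e\in\Phi_p$ is not spanned by $M'$.
Suppose that the core of $M'+e$ avoids the support of $a$. Then it avoids $p$, so it
is not contained in $\Phi_p$. Exchange a pair outside $\Phi_p$ for $e$. This keeps
the support and increases $|M'\cap\Phi_p|$. Hence after at most $m$ repetitions we
have a flower $\Psi=M'+e$ whose core has a pair $h$ in the support of $a$ in $M'$. No
pair of $\cE_0$ has been added, so $e_a\notin\Psi$.

Let $D$ consist of $a$ and the elements of $\Psi$. Then $r(D)=|D|-2$. The pair $h$
meets both the circuit in $\Psi$ and the circuit in $M'+a$. If these circuits are
disjoint, they are the only circuits in $D$. Then $\Psi-h$ is a matching of size $m$
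not spanning $a$, which is (i). Otherwise Lemma~\ref{kernel} gives a non-loop $x$
spanned by every circuit in $D$. If $x\in\Gamma$ we have (ii).

So assume that $x\notin\Gamma$, and put $N=M_x$. If $N$ does not span $a$ we have (i).
Otherwise the support of $a$ in $N$ contains a pair $h'\notin\Psi$, for else $N$ would
span a circuit in $D$, and hence $x$. The set $(N-h')\cup\{a,x\}$ is independent and
has rank $2m<r(\Psi)$. Lemma~\ref{pull} yields a matching $N'$ of size $m$ which
does not span $\{a,x\}$ and has $|N'\cap\Psi|>|N\cap\Psi|$. If $N'$ spans $a$, it does
not span $x$, and we repeat with $N'$ in place of $N$. After at most $m$ repetitions
we have (i). This completes Step 1.

\medskip

From now on we may assume that $r(\cE_0)=2|M\cap\cE_0|$. We maintain a list of
flowers with $m+1$ pairs, starting with the flowers $\Phi_e$, $e\notin\cE_0$. Their
cores form a hypergraph on $\cE\setminus\cE_0$, whose connected components we call
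{\bf parts}. For a part $K$ put $m_K=|M\cap K|$. By {\bf progress} we mean finding
(i), (ii), or a flower with $m+1$ pairs whose core meets two parts. In the last case
we add the flower to the list and return to this point. That can happen at most
$|\cE|$ times.

\medskip\noindent{\bf Step 2.} {\em A matching $N$ contained in a part $K$ with
$|N|>m_K$ gives progress.}

We modify $N$ and a matching $M'$ of size $m$, initially $M$. Unless progress is made,
the core of each flower $M'+e$ below lies in a single part. So exchanges preserve
$|M'\cap K|=m_K$. We also keep $N\subseteq K$ and $|N|>m_K$, so that
$N\not\subseteq M'$ throughout. We show how to increase $|M'\cap N|$. As this cannot
go on for ever, progress follows.

Fix $e\in N\setminus M'$ and put $L=\Phi_e-e$. This is a matching of size $m$ which
does not span $e$. If some $e'\in N$ is not spanned by $M'$, exchange a pair outside
$N$ for $e'$. This increases $|M'\cap N|$. Otherwise $M'$ spans $N$, and in particular
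$e$. Then $M'$ and $L$ have equal ranks and different spans, so some $p\in L$ is not
spanned by $M'$. Hence $p$ is not spanned by $N$ either. Let $C$ be the core of $M'+p$.

\begin{itemize}
\item If $C$ lies in a part other than $K$, exchange a pair of $C\setminus L$ for $p$
in $M'$.
\item If $C\subseteq N+p$, then $C\subseteq K$ and $C$ is also the core of $N+p$.
Exchange the same pair of $C\setminus L$ for $p$ in both $M'$ and $N$.
\item Otherwise $C\subseteq K$ and $C$ has a pair outside $N+p$. Exchange it for $p$
in $M'$. If $N+p$ is a matching, replace $N$ by $N+p$. If not, the core of $N+p$
differs from $C$, so it has a pair outside the original set $M'+p$. Exchange that
pair for $p$ in $N$.
\end{itemize}

In the third case $|M'\cap N|$ increases. In the first two cases $|M'\cap N|$ and
$N\setminus M'$ are unchanged while $|M'\cap L|$ increases, and we repeat with the
same $e$ and $L$. This happens at most $m$ times in succession, which completes
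Step 2.

No matching has more than $|M\cap\cE_0|$ pairs in $\cE_0$. So by Step 2 we may assume
that every matching of size $m$ which we meet has exactly $m_K$ pairs in each part $K$.

\medskip\noindent{\bf Step 3.} {\em A part $K$ with $r(K)\geq 2m_K+2$ gives progress.}

Call $\Theta\subseteq K$ a {\bf local flower} if it is a flower with $m_K+1$ pairs
whose core is the core of a listed flower. If a listed flower $\Phi$ has its core in
$K$, then $\Phi\cap K$ is a local flower.

Suppose that we apply Lemma~\ref{double} to a local flower $\Theta$ and a pair
$e\in K$ not spanned by it. Conclusion (a) gives progress by Step 2. In conclusion
(b), the element $x$ is spanned by a listed core, so $x\in\Gamma$ gives (ii). If
$x\notin\Gamma$, apply Lemma~\ref{pull} with $\Psi=\Theta+e$, $N=M_x\cap K$ and
$Y=\{x\}$. We get a matching of size $m_K+1$ in $K$, and Step 2 gives progress. So we
may assume that conclusion (c) always holds.

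Take a local flower $\Theta_0$ with core $C_0$. It has rank $2m_K+1$, so it does not
span some $e\in K$. Then $\Psi_0=\Theta_0+e$ has two disjoint cores $C_0$ and $C'$.
As $K$ is connected, there are listed cores $C_1,\ldots,C_t$ in $K$ such that $C_{i+1}$
meets $C_i$ for $0\leq i<t$ and $C_t$ meets $C'$.

Suppose that we have $\Psi_i\subseteq K$ as in (c), of rank $2m_K+2$ and with cores
$C_i$ and $C'$. Let $\Theta$ be a local flower with core $C_{i+1}$. Choose
$e\in\Psi_i$ not spanned by $\Theta$, and let $C''$ be the second core of $\Theta+e$.
If there is a pair $h\in C''\setminus\Psi_i$, replace $\Theta$ by $\Theta+e-h$ and
repeat. This increases $|\Theta\cap\Psi_i|$, so eventually $C''\subseteq\Psi_i$. Then
$C''$ is $C_i$ or $C'$. It is disjoint from $C_{i+1}$, so $C''=C'$, and we put
$\Psi_{i+1}=\Theta+e$.

The set $\Psi_t$ cannot exist, since $C_t$ meets $C'$. So progress must occur before
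we reach it, which completes Step 3.

\medskip

When Step 3 no longer applies, $r(K)\leq 2m_K+1$ for every part $K$. Then $\cE_0$ and
the parts form a partition as in (iii).\qed

\medskip

\noindent{\bf Proof of Theorem~\ref{matching}: }
We maintain a non-empty collection $\cM$ of matchings of a common size $m$, starting
with $\cM=\{\emptyset\}$. Let $\Gamma$ be the set of all elements of
${\sf M}(\cW,k)$ spanned by every member of $\cM$. This is a flat of rank at most
$2m$. We never list it, but we can test membership in it.

A {\bf round} consists of stages $t=0,1,\ldots$. At stage $t$ we have a sparse set
$X=\{x_1,\ldots,x_t\}\subseteq\Gamma$ of new elements. We work in the contraction by
$X$ and set aside the pairs of rank less than two there. By Lemma~\ref{submatching},
each $M\in\cM$ contains a matching of the contraction of size $m-t$. Since $M$ spans
$X$, an element not spanned by $M$ is not spanned by this matching in the contraction
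either. So Lemma~\ref{step} applies, with $m-t$ in place of $m$.

In outcome (iii), add the pairs set aside as singleton classes. The value of
(\ref{dual}) is then at most $m$, and the algorithm ends. In outcome (ii), record the
flower, put $x_{t+1}=x$ and pass to the next stage. A core has at least two pairs, so
this outcome requires $m-t\geq 1$. Hence a round has at most $m+1$ stages.

In outcome (i) with $t\geq1$, we convert the improvement into one at stage $t-1$. A
matching of size $m-t+1$ at stage $t$ is a matching at stage $t-1$ which does not span
$x_t\in\Gamma$, and so it is an improvement there. Suppose instead that $N$ has size
$m-t$ and does not span $y\in\Gamma$ at stage $t$. At stage $t-1$, the set
$N\cup\{x_t,y\}$ is independent of rank $2(m-t)+2$. The flower $\Phi$ recorded at that
stage has rank $2(m-t)+3$, and its core spans $x_t$. Lemma~\ref{pull}, with
$\Psi=\Phi$ and $Y=\{x_t,y\}$, gives a matching of size $m-t+1$ which does not span
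$\{x_t,y\}\subseteq\Gamma$. This too is an improvement at stage $t-1$.

Continuing in this way we get an improvement at stage $0$. If it is a matching $M$ of
size $m+1$, replace $\cM$ by $\{M\}$. Otherwise add the matching to $\cM$, which lowers
the rank of $\Gamma$. Then start a new round. There are at most $2m+1$ rounds for each
$m\leq|\cE|$. All new elements are subspaces of $\Lambda$, and at most $m$ of them are
contracted at any time. By Lemma~\ref{matroid}, the running time is polynomial.\qed

\section{Polynomial cases}\label{polys}

Let $G=(V,E)$ be a $2k$-edge-connected graph with $n$ vertices, where $k\geq 1$. The
cographic matroid of $G$ is binary. So we can compute vectors $b_e$, $e\in E$, in a
vector space $\Lambda_0$ over $GF(2)$ such that the vectors $b_e$ with $e\in F$ span a
space of dimension $|F|-c(F)+1$, for every $F\subseteq E$.

Let $\Lambda$ be the direct sum of $k$ copies of $\Lambda_0$, and let $W_e$ be the
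span of the $k$ copies of $b_e$. For $F\subseteq E$ put $W_F=\sum_{e\in F}W_e$, so that
\[ \dim W_F=k(|F|-c(F)+1). \]
Let $\cW$ consist of $k-1$ copies of $W_e$ for each $e\in E$. For $v\in V$, let $U_v$
be the sum of the spaces $W_e$ over the edges $e$ incident with $v$. For a
non-negative integer vector $x$, let $I_x$ consist of the first $x(v)$ copies of $U_v$,
for each $v$. Different vertices use different copies, even if their subspaces
coincide. We write $x+k$ for the vector with entries $x(v)+k$.

\begin{lemma}\label{encode}
A vector $x+k$ is the in-degree vector of a $k$-arc-strong orientation of $G$ if and
only if $x\geq0$, $x(V)=|E|-kn$ and $I_x$ is sparse in ${\sf M}(\cW,k)$.
\end{lemma}

\pf For $F\subseteq E$ let $V_F$ be the set of isolated vertices of $G-F$. We first
claim that $I_x$ is sparse if and only if
\begin{equation}\label{cond}
x(V_F)\leq |F|-k\,c(F)\quad\text{for all $F\subseteq E$ with $x(V_F)>0$.}
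\end{equation}
Note that $\dim W_F-(k-1)|F|-k=|F|-k\,c(F)$. The subspace $W_F$ has
$g(W_F)\leq|F|-k\,c(F)$ and $I_x[W_F]\geq x(V_F)$, so sparseness implies (\ref{cond}).
Conversely, given a subspace $S$, let $F=\{e:W_e\subseteq S\}$. Then
$g(S)\geq |F|-k\,c(F)$ and $I_x[S]=x(V_F)$. This proves the claim.

Suppose that a $k$-arc-strong orientation has in-degree vector $x+k$. Then $x\geq0$ and
$x(V)=|E|-kn$. If $V_F\neq\emptyset$, each component of $G-F$ is a proper subset of
$V$. It is therefore entered by at least $k$ arcs, all from $F$, and an isolated vertex
$v$ is entered by $x(v)+k$ of them. Summing over the components gives (\ref{cond}).

Conversely, assume that $x\geq 0$, $x(V)=|E|-kn$ and (\ref{cond}) holds, and put
$m=x+k$. Let $Y$ be a non-empty proper subset of $V$, let $Y'=V\setminus Y$, and let $F$
be the set of edges meeting $Y'$. We claim that
\[ x(Y')\leq |F|-k(|Y'|+1). \]
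If $x(Y')>0$, this follows from (\ref{cond}), since $Y'\subseteq V_F$ and
$c(F)\geq|Y'|+1$. If $x(Y')=0$, it holds because $F$ is the set of edges between the
classes of a partition of $V$ into $|Y'|+1$ sets, and each class is left by at least
$2k$ edges. As $|F|=|E|-i(Y)$ and $m(V)=|E|$, the inequality says that
$m(Y)\geq i(Y)+k$. By Theorem~\ref{hakimi} there is an orientation with in-degree
vector $m$, and it is $k$-arc-strong.\qed

\medskip

We now consider lists of the form $\{l(v),l(v)+2,\ldots,u(v)\}$, where
$l(v)\equiv u(v)\pmod 2$ and $u(v)\leq d(v)$. Values below $k$ are of no use, so we may
assume that $k\leq l(v)\leq u(v)$. Let $X_0=I_{l-k}$. Let $\cE$ consist of
$(u(v)-l(v))/2$ pairs of further copies of $U_v$, for each $v\in V$. By
Lemma~\ref{encode}, a solution can exist only if $X_0$ is sparse and $|E|-l(V)$ is even.
In that case $|E|-l(V)\geq 0$, by (\ref{cond}) with $F=E$ and because $|E|\geq kn$.

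\begin{theorem}\label{parity}
Suppose that $X_0$ is sparse and $|E|-l(V)$ is even. Then $G$ has a $k$-arc-strong
orientation with $d^-(v)\in\{l(v),l(v)+2,\ldots,u(v)\}$ for all $v$ if and only if
\[ |X|+\sum_i\left\lfloor r_{X_0\cup X}(\cE_i)/2\right\rfloor\ \geq\ \frac{|E|-l(V)}{2} \]
for every set $X$ of new elements with $X_0\cup X$ sparse and every partition
$\cE_1,\cE_2,\ldots$ of $\cE$. Such an orientation, or a set and a partition violating
the inequality, can be found in polynomial time.
\end{theorem}

\pf By Lemma~\ref{encode}, the orientation exists if and only if $\cE$ has a matching of
size $(|E|-l(V))/2$ in the contraction of ${\sf M}(\cW,k)$ by $X_0$. A matching of this
size which uses $y(v)$ pairs at $v$ corresponds to the in-degree vector $l+2y$. The
contraction is ${\sf M}(\cW+X_0,k)$, and its description has polynomial size because
$k\leq|E|$. Now apply Theorems~\ref{matching} and~\ref{hakimi}.\qed

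\medskip

To pass from progressions to tame lists we use local improvement, as Cornu\'ejols
\cite{Cor} and Seb\H{o} \cite{Seb} did for general factors.

\medskip

\noindent{\bf Proof of Theorem~\ref{main}: }
If $G$ is not $2k$-edge-connected, there is no solution. Otherwise let $\cal J$ be the
set of in-degree vectors of $k$-arc-strong orientations, which is non-empty by
Theorem~\ref{nw}. By Lemma~\ref{encode} and (\ref{cond}) with $F=E$, the members of
$\cal J$ correspond to the bases of the restriction of ${\sf M}(\cW,k)$ to the copies
of the spaces $U_v$. So a first member of $\cal J$ can be found greedily.

Basis exchange also gives the following property. Let $z,y\in\cal J$ with
$z(v)\neq y(v)$. Then we can move $z(v)$ one unit towards $y(v)$, and move some other
coordinate $z(w)$ one unit towards $y(w)$, so that the resulting vector is in $\cal J$.
We call this a {\bf move at $v$} with {\bf partner} $w$.

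For $z\in\cal J$ let $\Delta(z)$ be the sum over $v$ of the distance from $z(v)$ to
$B_v$. Suppose that we have $m\in\cal J$ with $\Delta(m)>0$. If $m(v)\in B_v$, let
$P_v$ be the maximal progression with difference two that lies in $B_v$ and contains
$m(v)$. Otherwise let $P_v=\{m(v)\}$.

We claim that if some $y\in\cal J$ has $\Delta(y)=0$, then there is $z\in\cal J$ with
$\Delta(z)<\Delta(m)$ and $z(v)\in P_v$ for all but at most two vertices $v$. Start with
$z=m$ and make a move at a vertex $s$ with $m(s)\notin B_s$. As the lists are tame,
moving a coordinate $z(v)\notin B_v$ one unit towards $y(v)$ lowers its distance from
$B_v$ by one. Hence $\Delta$ drops, unless the coordinate of the partner $w$ has just
left $B_w$. In that case $\Delta$ is unchanged, and we make the next move at $w$. This
returns its coordinate to $B_w$, two units from where it was. Continue in this way
until $\Delta$ drops. It must do so, because every move brings $z$ closer to $y$. Apart
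from $s$ and the last partner, every coordinate has changed only in steps of two
between members of its list. This proves the claim.

Now try all choices of two vertices, and all choices of values for their in-degrees
which lower the sum of their two distances. For each choice apply
Theorem~\ref{parity}, with the list $P_v$ at every other vertex $v$. Any solution has a
smaller value of $\Delta$, and we continue from it. If there is none, the claim shows
that the required orientation does not exist. Initially $\Delta(m)\leq 2|E|$, so the
whole procedure is polynomial.\qed

\section{Remarks and open problems}\label{remarks}

Theorem~\ref{matching} also covers count matroids of graphs. Give each vertex $a$
coordinates, represent an edge by the span of the coordinates of its two ends, and take
$\cW=\emptyset$ and $0\leq k<2a$. The sparse sets are then the edge sets $I$ such that
$|J|\leq a|V(J)|-k$ for every non-empty $J\subseteq I$. So matroid parity is
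deterministically polynomial for these matroids, including the two-dimensional generic
rigidity matroid ($a=2$, $k=3$). This complements the min-max theorem of Makai
\cite{Mak}.

We have made no attempt to optimize the running time. The certificate in
Theorem~\ref{parity} has polynomial size and can be checked in polynomial time, but it
is expressed in terms of subspaces of $\Lambda$.

\begin{problem}
Can the obstructions to a strong orientation with prescribed parities be described
purely in terms of sets of vertices and edges?
\end{problem}

Theorems~\ref{main} and~\ref{hard} leave open how much of the input may be oriented in
advance.

\begin{problem}
Is the completion problem of Theorem~\ref{hard} polynomial when the number of arcs in
the input is bounded by a constant?
\end{problem}

Finally, Iwata and Kobayashi \cite{IK} solved the weighted parity problem for matroids
given by a matrix. This suggests the following question.

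\begin{problem}
Given a cost for each possible in-degree of each vertex, convex along the allowed
progression, can a cheapest $k$-arc-strong orientation with prescribed parities be found
in polynomial time?
\end{problem}

\end{document}
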